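\documentclass[10pt]{article}

\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\herdisc}{herdisc}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Bipartite decompositions and discrepancy of point-hyperplane incidence graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
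We show that the incidence graph of $m$ points and $n$ hyperplanes in $\R^d$ is a signed sum of complete bipartite subgraphs $K_{r,s}$ whose sizes satisfy $\sum (rs/mn)^{\frac{d+1}{d+3}}\le (mn)^{o(1)}$, and that the exponent is best possible. We deduce that the largest discrepancy of $m$ points in $\R^d$ with respect to hyperplanes is $m^{\frac12-\frac1{d+1}+o(1)}$. To our knowledge, this was previously known only in the plane. We also find the optimal rate at which incidence matrices can be approximated by matrices of low rank.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $m$ points and $Q$ a set of $n$ hyperplanes in $\R^d$, where $d\ge2$. The \emph{incidence graph} $G(P,Q)$ joins $p\in P$ to $q\in Q$ whenever $p\in q$. We write $I$ for its number of edges and $M$ for its $m\times n$ matrix of zeros and ones. Throughout, $\eta>0$ is arbitrarily small, and $f\lesssim g$ means $f\le Cg$ for a constant $C$ depending only on $d$ and $\eta$.

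Apfelbaum and Sharir \cite{AS} proved that if $I$ is large enough, then $G(P,Q)$ contains a $K_{r,s}$ with $rs\gtrsim (I/mn)^{d-1}mn$. They also gave examples in which $rs\lesssim (I/mn)^{(d+1)/2}mn$ for every $K_{r,s}$. Do \cite{Do} showed that the second bound is tight up to logarithmic factors for $d=4,5$. Milojevi\'c, Sudakov and Tomon \cite{MST} showed that the first is tight if arbitrary fields are allowed.

These results locate one cluster of incidences. Can the whole graph be assembled from large clusters, with every incidence counted exactly once? We measure this as follows.

\begin{definition}\label{def:signed}
A \emph{signed decomposition} of $G(P,Q)$ is an identity
$$M=\sum_t \sigma_t\one_{A_t\times B_t},\qquad \sigma_t\in\{1,-1\},$$
in which each $A_t\times B_t$ is a complete bipartite subgraph of $G(P,Q)$. Its \emph{depth} is the largest number of these subgraphs that share an edge. Its \emph{$\alpha$-cost} is $\sum_t\left(|A_t||B_t|/mn\right)^\alpha$.
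\end{definition}

The smaller $\alpha$ is, the more heavily the cost penalizes small subgraphs. Our main result identifies the critical exponent in every dimension.

\begin{theorem}\label{thm:main}
Every incidence graph of $m$ points and $n$ hyperplanes in $\R^d$ has a signed decomposition whose depth and $\frac{d+1}{d+3}$-cost are both $\lesssim (mn)^\eta$. The exponent $\frac{d+1}{d+3}$ cannot be replaced by a smaller one.
\end{theorem}

It follows that for any $\eps>0$, about $\eps^{-(d+1)/2}(mn)^\eta$ terms reproduce $M$ in all but $\eps mn$ entries. It also follows that the largest term has $\gtrsim (I/mn)^{(d+3)/2}(mn)^{1-\eta}$ edges, with no assumption on $I$. The decomposition carries more information than a large subgraph, or even a cover by large subgraphs. Being a linear identity, it controls sums over hyperplanes in which there is cancellation.

Our main application is of this kind. Let
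$$\disc_d(m):=\max_{P\subset\R^d,\ |P|\le m}\ \min_{\chi:P\to\{1,-1\}}\ \max_{q}\Big|\sum_{p\in P\cap q}\chi(p)\Big|,$$
where $q$ ranges over all hyperplanes. For half-spaces the analogous quantity has order $m^{\frac12-\frac1{2d}}$, by results of Alexander \cite{Al} and Matou\v{s}ek \cite{Mat}, and this is also an upper bound for hyperplanes. Chazelle and Lvov \cite{CL} showed that lines in the plane do better: $\disc_2(m)$ is $m^{1/6}$ up to logarithmic factors. Adibelli and Tomon \cite{AT} recently studied higher dimensions through the factorization norm $\gamma_2$. They obtained a lower bound with exponent $\frac12-\frac1{d+1}$, and upper bounds from simplicial partitions. As far as we know, matching bounds were not available for any $d\ge3$. We show that their lower bound gives the correct exponent.

\begin{theorem}\label{thm:disc}
For all $d\ge2$ and $m\ge2$,
$$\frac{m^{\frac12-\frac1{d+1}}}{\log m}\ \lesssim\ \disc_d(m)\ \lesssim\ m^{\frac12-\frac1{d+1}+\eta}.$$
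Moreover, $\gamma_2(M)\lesssim m^{\frac12-\frac1{d+1}+\eta}$ for the incidence matrix $M$ of $m$ points and any number of hyperplanes in $\R^d$.
\end{theorem}

The second application has no loss depending on $m$ or $n$. Here $\|\cdot\|_F$ is the Frobenius norm.

\begin{theorem}\label{thm:rank}
For every incidence matrix $M$ in $\R^d$ and every integer $k\ge1$, there is an integer matrix $L$ of rank at most $k$ with
$$\|M-L\|_F^2\lesssim k^{-\frac2{d+1}+\eta}\,mn.$$
Conversely, for every $k$ there is an incidence matrix $M$ in $\R^d$ such that $\|M-L\|_F^2\gtrsim k^{-\frac{2}{d+1}}mn$ for all real matrices $L$ of rank at most $k$.
\end{theorem}

The geometric input is an incidence bound for configurations in which both the points and the hyperplanes are \emph{nondegenerate}. We prove it in Section \ref{sec:nondeg}. In Section \ref{sec:decomp} we construct the decomposition by induction on the dimension. Section \ref{sec:appl} contains the two applications and the example showing that all three theorems are sharp. We close with some limitations of the method.

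\section{Incidence with nondegenerate points and hyperplanes}\label{sec:nondeg}

Let $G$ be a subgraph of $G(P,Q)$. We write $|G|$ for its number of edges, and $N(p)$ and $N(q)$ for neighborhoods in $G$. We call $G$ \emph{nondegenerate} if both of the following hold.
\begin{itemize}
\item For each $q\in Q$ and each $(d-2)$-flat $F\subset q$, at most half of the points in $N(q)$ lie in $F$.
\item For each $p\in P$ and each line $\ell$ through $p$, at most half of the hyperplanes in $N(p)$ contain $\ell$.
\end{itemize}
A condition of the first type was introduced by Elekes and T\'oth \cite{ET}. It leads to the bound $I\lesssim (mn)^{\frac d{d+1}}+mn^{1-\frac1{d-1}}$, which is the main tool in \cite{AS,Do}. We show that the second term can be dropped when both conditions hold, at the price of an $\eta$.

\begin{theorem}\label{thm:nondeg}
Every nondegenerate subgraph $G$ of $G(P,Q)$ satisfies $|G|\lesssim (mn)^{\frac d{d+1}+\eta}$.
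\end{theorem}

We need a partition that behaves well with respect to flats of all dimensions. A hyperplane \emph{splits} a set if it contains some but not all of its points.

\begin{lemma}\label{lem:partition}
For $0<\eta<1$ there is $C=C(d,\eta)$ such that for every $R\ge1$, every finite set $P\subset\R^d$ has a partition with the following properties.
\begin{enumerate}[(a)]
\item The parts split by any given hyperplane contain at most $CR^{\eta-1}|P|$ points in total.
\item For $0\le e\le d$, any $e$-flat meets at most $CR^{e+\eta}$ parts.
\end{enumerate}
\end{lemma}

Property (a) is a known regularity statement (see \cite{TY}), but we need (a) and (b) for the same partition. The proof uses constant-degree polynomial partitioning as in \cite{ST,FPSSZ}. For a real polynomial $g$, call the connected components of $\{g\ne0\}$ its \emph{cells}. We use two facts.
\begin{enumerate}[(P1)]
\item (Guth and Katz \cite{GK}.) For a finite multiset $S\subset\R^k$ and $r\ge1$, there is a nonzero polynomial of degree $O_k(r)$ each of whose cells contains at most $|S|/r^k$ points of $S$.
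\item (Solymosi and Tao \cite[Theorem A.2]{ST}.) Let $Z\subset\C^d$ be an algebraic set of dimension at most $k$ and degree at most $\Delta$. If $g$ has degree at most $r$, where $r\ge1$, then $Z\cap\R^d$ meets $O_{d,\Delta}(r^k)$ cells of $g$.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:partition}]
We prove the statement for $P$ contained in an irreducible variety $Z\subset\C^d$ of dimension $k$ and degree at most $\Delta$, with $C$ also depending on $k$ and $\Delta$. The lemma is the case $Z=\C^d$. We induct on $k$, the case $k=0$ being trivial.

Fix a large constant $r=r(d,\eta,\Delta)$, and induct further on $\lceil\log_rR\rceil$. If $R\le r$, the partition with one part works for any $C\ge r$. Suppose $R>r$. Choose $k$ coordinates that are algebraically independent on $Z$, and apply (P1) to the projection of $P$ onto them. This gives a polynomial $g$ on $\R^d$ of degree $O_d(r)$, not identically zero on $Z$, with at most $|P|/r^k$ points in each cell.

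Partition the points in each cell using the parameter $R/r$. The other points lie in $Z\cap\{g=0\}$. By B\'ezout's theorem this set has a bounded number of irreducible components, each of dimension less than $k$ and of bounded degree. Assign each such point to one component, and partition the points of each component using the parameter $R$. By induction on $k$, these last parts together satisfy (a) and (b) with some constant $C'=C'(d,\eta,k,\Delta)$.

A hyperplane containing $Z$ splits nothing. Any other hyperplane meets $Z$ in dimension at most $k-1$. By (P2) it contains points of $P$ from at most $C_1r^{k-1}$ cells, where $C_1=C_1(d,\Delta)$. So the parts that it splits contain at most
$$C_1r^{k-1}\cdot C(R/r)^{\eta-1}\frac{|P|}{r^k}+C'R^{\eta-1}|P|=(C_1r^{-\eta}C+C')R^{\eta-1}|P|$$
points. Likewise an $e$-flat meets at most $C_1r^e$ cells, and hence at most $(C_1r^{-\eta}C+C')R^{e+\eta}$ parts. Taking $C_1r^{-\eta}\le\frac12$ and $C=\max(r,2C')$ closes the induction.
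\end{proof}

The proof of Theorem \ref{thm:nondeg} counts $d$-tuples of nearby points that span a hyperplane, an idea taken from \cite{ET}. The difficulty is that the points of a hyperplane in a small part may lie in a flat of low dimension. We therefore use many scales, and record the dimension of this flat at each one. A low dimension limits the number of points on the hyperplane. A high dimension at a fine scale gives many spanning tuples, which limits the number of hyperplanes through a point. The two effects balance.

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
We may assume that $\eta\le\frac14$, that $mn$ is large, and that $G$ has an edge. Nondegeneracy then forces $m\ge2$. With $C$ from Lemma \ref{lem:partition}, put
$$\eps=\frac{|G|}{mn},\qquad R=(mn)^\eta,\qquad \Lambda=CR^\eta,\qquad J=\lceil 3/\eta\rceil,\qquad \delta=\frac1{12J}.$$
Since $mn$ is large, $\Lambda\le R^{2\eta}\le R^{1/2}$. Hence $\Lambda^J\le(mn)^{8\eta}$ and $(\Lambda/R)^Jm<1$.

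\step{1} We build nested partitions $\PP_0,\dots,\PP_J$ of $P$.

Let $\PP_0=\{P\}$, and obtain $\PP_{i+1}$ by applying Lemma \ref{lem:partition} to each part of $\PP_i$. If a hyperplane splits a part, it also splits the parent of that part. So the parts of $\PP_i$ split by a given hyperplane contain at most $(\Lambda/R)^im$ points. In particular no hyperplane splits a part of $\PP_J$, so these parts are single points.

Let $A_i(p)$ be the part of $\PP_i$ containing $p$. For an edge $(p,q)$ of $G$, put $k_i=|N(q)\cap A_i(p)|$. Thus $k_0=|N(q)|$ and $k_J=1$.

\step{2} After discarding at most $(\frac12+J\delta)|G|$ edges, every remaining edge satisfies
\begin{equation}\label{eq:boost}
k_i\ge\delta\eps(R/\Lambda)^i|A_i(p)|\qquad\text{whenever }|A_i(p)|\ge2.
\end{equation}
Here and below, $N(q)$ and $k_i$ always refer to the original graph $G$.

First discard $(p,q)$ if $q$ contains some $A_i(p)$ with at least two points. Such a $q$ contains the smallest of these parts, and hence a line through $p$ that depends only on $p$. By nondegeneracy we lose at most half of the edges at each point.

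Next, for each $i<J$, discard $(p,q)$ if $q$ splits $A_i(p)$ and the inequality in \eqref{eq:boost} fails. For fixed $i$ and $q$, this removes at most $\delta\eps(R/\Lambda)^i\cdot(\Lambda/R)^im=\delta\eps m$ edges. Summing over $q$ gives at most $\delta|G|$ for each $i$.

\step{3} After discarding at most $2J\delta|G|$ further edges, we can attach integers $0\le e_0,\dots,e_{J-1}\le d-1$ to each remaining edge $(p,q)$ so that
\begin{equation}\label{eq:outside}
\text{every flat of dimension less than $e_i$ misses at least $2^{-d-1}\delta k_i$ points of }N(q)\cap A_i(p),
\end{equation}
and
\begin{equation}\label{eq:growth}
k_i\le 2^d\delta^{-2}\Lambda R^{e_i}k_{i+1}.
\end{equation}

Call a set of points \emph{spread} if no proper subflat of its affine span contains more than half of it. Every nonempty finite set $S\subset q$ has a spread subset of size at least $2^{-d}|S|$. To see this, pass to a proper subflat containing more than half of the current set for as long as one exists.

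Fix $q$, $i<J$ and $A\in\PP_i$. Remove such spread subsets from $N(q)\cap A$, one at a time, until at most a $\delta$ fraction is left. Discard the edges from $q$ to the leftover points. Each subset $S$ that we removed has $|S|\ge2^{-d}\delta k_i$. For $p\in S$, let $e_i$ be the dimension of the span of $S$. Then \eqref{eq:outside} holds because $S$ is spread.

By Lemma \ref{lem:partition}(b), $S$ meets at most $\Lambda R^{e_i}$ parts of $\PP_{i+1}$. So at most $\delta|S|$ points $p\in S$ have $k_{i+1}<\delta|S|/(\Lambda R^{e_i})$. Discard the corresponding edges. The others satisfy \eqref{eq:growth}. For each $i$ we have discarded at most $2\delta|G|$ edges.

\step{4} Call the remaining edges \emph{good}; there are at least $|G|/4$ of them. For a good edge and $1\le j\le d-1$, let $i_j$ be the largest $i$ with $e_i\ge j$, or $0$ if there is none. Call $(i_1,\dots,i_{d-1})$ the \emph{type} of the edge. We claim that
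\begin{equation}\label{eq:type}
R^{i_1+\dots+i_{d-1}}\gtrsim \eps m\,\Lambda^{-J}R^{-d}.
\end{equation}

Indeed, at most $i_j+1$ indices $i$ have $e_i\ge j$, so $\sum_ie_i\le d+\sum_ji_j$. Multiplying \eqref{eq:growth} over all $i$ gives $k_0\lesssim\Lambda^JR^{\sum e_i}$, while \eqref{eq:boost} gives $k_0\ge\delta\eps m$.

\step{5} Each point lies in $\lesssim (mn)^{9d\eta}\eps^{-d}/m$ good edges of any given type.

Let $(p,q)$ be such an edge. Choose $p_1,\dots,p_{d-1}$ in turn, with $p_j\in N(q)\cap A_{i_j}(p)$ outside the $(j-1)$-flat spanned by $p,p_1,\dots,p_{j-1}$. There are $\gtrsim k_{i_j}$ choices for $p_j$. If $e_{i_j}\ge j$, this is \eqref{eq:outside}. Otherwise $i_j=0$, and it follows from the nondegeneracy condition at $q$. In both cases $|A_{i_j}(p)|\ge2$, so \eqref{eq:boost} applies.

Consequently, among all tuples in $A_{i_1}(p)\times\dots\times A_{i_{d-1}}(p)$, the proportion that together with $p$ span $q$ is
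$$\gtrsim\ \prod_{j=1}^{d-1}\eps(R/\Lambda)^{i_j}\ \gtrsim\ \eps^dm\,\Lambda^{-Jd}R^{-d}\ \ge\ \eps^dm\,(mn)^{-9d\eta},$$
by \eqref{eq:type}. A tuple spans at most one hyperplane with $p$, and the claim follows.

\medskip
There are at most $J^{d-1}$ types. Summing over types and points gives $|G|\lesssim(mn)^{9d\eta}\eps^{-d}$, that is, $|G|^{d+1}\lesssim(mn)^{d+9d\eta}$. Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of the decomposition theorem}\label{sec:decomp}

The plan is as follows. As in \cite{AS,Do}, a degenerate hyperplane is replaced by a subflat, and a degenerate point by a line. We repeat this until the incidences not yet accounted for form a nondegenerate graph. That graph is sparse by Theorem \ref{thm:nondeg}, and can be split into stars.

The other incidences come from configurations of lower dimension, but these overlap, and the overlaps must be subtracted exactly. Those among the lines of one point, or among the subflats of one hyperplane, are again configurations of lower dimension. Those between a line and a subflat are only entrywise products of such configurations. This is the reason for the cost in Definition \ref{def:signed}: its exponent is preserved under entrywise products.

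For the induction we allow weights and repeated objects. A \emph{$d$-pattern} is a $0/1$ matrix $M$, with row set $A$ and column set $B$, for which there are vectors $u_a,v_b\in\R^{d+1}$ such that $M(a,b)=1$ exactly when $\langle u_a,v_b\rangle=0$. Incidence matrices in $\R^d$ are $d$-patterns, by homogeneous coordinates.

Given nonnegative weights $\mu$ on $A$ and $\nu$ on $B$, a \emph{$K$-decomposition with exponent $\alpha$} of a $0/1$ matrix is an expression $\sum_t\sigma_t\one_{A_t\times B_t}$ for it as a signed sum of all-ones submatrices, with depth at most $K$ and
$$\sum_t\big(\mu(A_t)\nu(B_t)\big)^\alpha\le K\big(\mu(A)\nu(B)\big)^\alpha.$$
The matrix is \emph{$K$-decomposable} if it has such a decomposition for every choice of weights. A $K$-decomposition remains one when $\alpha$ is increased.

\begin{theorem}\label{thm:weighted}
For $d\ge1$, every $m\times n$ $d$-pattern is $K$-decomposable with exponent $\frac{d+1}{d+3}$, where $K\lesssim(mn)^\eta$.
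\end{theorem}

With unit weights this is the first assertion of Theorem \ref{thm:main}. We begin with two lemmas. The entrywise product is denoted by $\circ$.

\begin{lemma}\label{lem:product}
If $M$ is $K$-decomposable and $M'$ is $K'$-decomposable, both with exponent $\alpha$, then $M\circ M'$ is $KK'$-decomposable with exponent $\alpha$.
\end{lemma}

\begin{proof}
Take a $K$-decomposition of $M$. For each term $A_t\times B_t$, take a $K'$-decomposition of $M'$ for the weights $\mu\one_{A_t}$ and $\nu\one_{B_t}$, and intersect its terms with $A_t\times B_t$. Multiplying the signs gives a decomposition of $M\circ M'$ of depth at most $KK'$. The terms arising from $t$ contribute at most $K'(\mu(A_t)\nu(B_t))^\alpha$ to the sum.
\end{proof}

\begin{lemma}\label{lem:drop}
Let $d\ge2$. Suppose each row $a$ has a subspace $V_a\subset\R^{d+1}$ of dimension at least $2$, and each column $b$ has a vector $v_b\in\R^{d+1}$. Then the matrix $M'(a,b)=\one[V_a\perp v_b]$ is a $(d-1)$-pattern.
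\end{lemma}

\begin{proof}
Since $\dim V_a\ge2$, a generic $z\in\R^{d+1}$ has the following property: whenever $M'(a,b)=0$, the functionals $\langle\cdot,z\rangle$ and $\langle\cdot,v_b\rangle$ are linearly independent on $V_a$. So a generic $u'_a\in V_a\cap z^\perp$ is orthogonal to $v_b$ exactly when $M'(a,b)=1$. Now project each $v_b$ orthogonally to $z^\perp\cong\R^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
We induct on $d$. Put $\alpha=\frac{d+1}{d+3}\ge\frac12$. If either total weight is zero, use single entries. Otherwise normalize both totals to $1$, and refer to $\sum_t(\mu(A_t)\nu(B_t))^\alpha$ as the cost.

The rows and columns with zero vectors are handled by two disjoint all-ones submatrices, so we may delete them. We may also merge rows with proportional vectors, adding their weights, and likewise for columns. If $d=1$, what remains has at most one entry $1$ in each row and column. Its cost is at most $1$ by the Cauchy--Schwarz inequality. From now on $d\ge2$. In a generic affine chart of projective space, the rows are distinct points and the columns are distinct hyperplanes in $\R^d$.

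\step{1} It suffices to decompose submatrices in which the row weights agree within a factor $2$, and so do the column weights.

Treat each entry $1$ whose row or column has weight less than $(mn)^{-2}$ as a term by itself. These terms cost at most $mn\cdot(mn)^{-2\alpha}\le1$. The other rows and columns fall into $O(\log 2mn)$ dyadic weight classes, and we handle each pair of classes separately.

Fix such a pair, with $m'$ rows and $n'$ columns, and let $M$ now denote this submatrix. By symmetry assume $m'\le n'$.

\step{2} We can give each row $a$ a list of two-dimensional subspaces containing $u_a$, and each column $b$ a list of two-dimensional subspaces containing $v_b$, with the following properties. All lists have length at most $L=1+\log_2mn$. Moreover,
\begin{equation}\label{eq:split}
M=\one_G+M_{\rm row}+M_{\rm col}-M_{\rm row}\circ M_{\rm col},
\end{equation}
where $G$ is nondegenerate. Here $M_{\rm row}(a,b)$ indicates that some subspace on the list of $a$ is orthogonal to $v_b$, and $M_{\rm col}(a,b)$ indicates that some subspace on the list of $b$ is orthogonal to $u_a$.

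Start with empty lists, and let $G$ be the graph of $M$. Suppose a two-dimensional subspace containing $u_a$ is orthogonal to $v_b$ for more than half of the current neighbors $b$ of a row $a$. Then add it to the list of $a$, and delete those edges. Do the same for columns, and continue in any order for as long as possible.

Each addition more than halves the degree of its vertex, which bounds the length of the lists. The subspaces in question correspond to lines through a point and to $(d-2)$-flats in a hyperplane, so the final graph $G$ is nondegenerate. The deleted edges are exactly those where $M_{\rm row}$ or $M_{\rm col}$ equals $1$. This gives \eqref{eq:split}.

\step{3} The matrix $\one_G$ has a decomposition of depth at most $1$ and cost $\lesssim(mn)^\eta$.

Use the stars $\{a\}\times N(a)$. Rows have weight at most $2/m'$ and columns have weight at most $2/n'$. By concavity and Theorem \ref{thm:nondeg}, the cost is at most
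$$\sum_a\left(\frac{4|N(a)|}{m'n'}\right)^\alpha\le 4(m')^{1-\alpha}\left(\frac{|G|}{m'n'}\right)^\alpha\lesssim (m')^{\frac2{d+3}}(m'n')^{-\frac1{d+3}+\eta}\le(mn)^\eta.$$
The last inequality uses $m'\le n'$.

\step{4} Each of $M_{\rm row}$ and $M_{\rm col}$ is a signed sum of $\lesssim L^{d^2}$ $(d-1)$-patterns, all of which are entrywise at most $M$.

By symmetry we consider $M_{\rm row}$. Let $\mathcal V_a$ be the set of all sums of nonempty collections of subspaces from the list of $a$, ordered by inclusion. Every member of $\mathcal V_a$ is a sum of at most $d$ subspaces from the list, and every chain has at most $d$ members. So $\mathcal V_a$ has $\lesssim L^{d^2}$ chains. We claim that
\begin{equation}\label{eq:chains}
M_{\rm row}(a,b)=\sum_{c}(-1)^{|c|-1}\,\one[\max c\perp v_b],
\end{equation}
where $c$ ranges over the nonempty chains in $\mathcal V_a$.

The chains that contribute are those contained in $\{V\in\mathcal V_a:V\perp v_b\}$. This set is empty if $M_{\rm row}(a,b)=0$. Otherwise it has a greatest element $V^*$, because it is closed under sums. Adding or removing $V^*$ pairs off all its nonempty chains except $\{V^*\}$, and paired chains have opposite signs. This proves \eqref{eq:chains}.

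For every row, list the subspaces $\max c$ for the chains of odd size, and separately for the chains of even size. Pad these lists to a common length with copies of $\R^{d+1}$, which is orthogonal to no $v_b$. Then \eqref{eq:chains} writes $M_{\rm row}$ as a signed sum of $\lesssim L^{d^2}$ matrices of the form $\one[V_a\perp v_b]$, with $u_a\in V_a$ and $\dim V_a\ge2$. Each is at most $M$, and is a $(d-1)$-pattern by Lemma \ref{lem:drop}.

\step{5} We assemble the decomposition.

By induction, each pattern from Step 4 is $K$-decomposable with $K\lesssim(mn)^\eta$ and exponent $\frac d{d+2}$, hence also with exponent $\alpha$. By Lemma \ref{lem:product}, the entrywise product of two of them is $K^2$-decomposable. Substitute into \eqref{eq:split} and expand. All terms are all-ones submatrices of $M$, and the total depth and cost are $\lesssim L^{2d^2}(mn)^{2\eta}$. Summing over the pairs of classes in Step 1 gives depth and cost $\lesssim(mn)^{3\eta}$. Since $\eta$ is arbitrary, the induction is complete.
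\end{proof}

\section{Proofs of the discrepancy and rank bounds}\label{sec:appl}

Given probability weights $\mu,\nu$, let $\widetilde M$ be the matrix with entries $\sqrt{\mu(a)\nu(b)}\,M(a,b)$. Let $\|\cdot\|_\tr$ denote the sum of the singular values. We use the following formula \cite{LSS}, which may be taken as the definition of $\gamma_2$:
\begin{equation}\label{eq:gamma}
\gamma_2(M)=\max_{\mu,\nu}\|\widetilde M\|_\tr.
\end{equation}
The \emph{hereditary discrepancy} of a set system is the largest discrepancy of its restriction to a subset of the points. Matou\v{s}ek, Nikolov and Talwar \cite{MNT} proved that for a system of $n\ge2$ sets with incidence matrix $M$,
\begin{equation}\label{eq:MNT}
\frac{\gamma_2(M)}{\log n}\lesssim\herdisc(M)\lesssim\gamma_2(M)\sqrt{\log n}.
\end{equation}
Note also that hyperplanes cut out at most $(m+1)^d$ distinct subsets of an $m$-point set, since each subset is determined by at most $d$ points that span it affinely.

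Both applications come from truncating the decomposition. Consider a $K$-decomposition of $M$ with exponent $\alpha\in[\frac12,1)$ for probability weights, where $K\ge1$. Order the terms so that the numbers $w_t=\mu(A_t)\nu(B_t)$ are nonincreasing. Then $w_t\le(K/t)^{1/\alpha}$. Let $L_k$ be the sum of the first $k$ terms, an integer matrix of rank at most $k$, and let $S_k=M-L_k$. The depth is at most $K$, so the Cauchy--Schwarz inequality in each entry gives
\begin{equation}\label{eq:tail}
\|\widetilde S_k\|_F^2\le K\sum_{t>k}w_t\le K^2(K/k)^{\frac{1-\alpha}\alpha}\le K^3k^{-\frac{1-\alpha}{\alpha}}.
\end{equation}
For $\alpha=\frac{d+1}{d+3}$ we have $\frac{1-\alpha}\alpha=\frac2{d+1}$ and $\frac1{2\alpha}=\frac12+\frac1{d+1}$.

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:disc}]
Repeated columns do not affect $\gamma_2$ or the discrepancy, so we may assume $n\le(m+1)^d$. Fix $\mu,\nu$. Theorem \ref{thm:weighted} gives a $K$-decomposition with $K\lesssim m^\eta$, which we truncate at $k=m$. The term with index $t$ has weighted trace norm $\sqrt{w_t}$, so
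$$\|\widetilde L_m\|_\tr\le\sum_{t\le m}(K/t)^{\frac12+\frac1{d+1}}\lesssim Km^{\frac12-\frac1{d+1}}.$$
The matrix $\widetilde S_m$ has $m$ rows, so \eqref{eq:tail} gives
$$\|\widetilde S_m\|_\tr\le\sqrt m\,\|\widetilde S_m\|_F\le K^{3/2}m^{\frac12-\frac1{d+1}}.$$
After adjusting $\eta$, \eqref{eq:gamma} gives the bound on $\gamma_2(M)$, and \eqref{eq:MNT} gives the bound on $\disc_d(m)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:rank}]
Apply Lemma \ref{lem:partition} with $\eta=\frac12$ and $R=k^2$. By (b) with $e=d$, there are $\lesssim k^{2d+1}$ parts. Move all points of each part to one of its points, and let $M'$ be the resulting matrix. Only entries belonging to split parts change, so $\|M-M'\|_F^2\lesssim mn/k$ by (a).

The matrix $M'$ has $\lesssim k^{2d+1}$ distinct rows, and hence $\lesssim k^{d(2d+1)}$ distinct columns. Apply Theorem \ref{thm:weighted} to the matrix of distinct rows and columns, with the multiplicities as weights. This gives a $K$-decomposition of $M'$ for uniform weights, with $K\lesssim k^{\eta/3}$. By \eqref{eq:tail}, its first $k$ terms add up to a matrix $L$ with $\|M'-L\|_F^2\lesssim k^{-\frac2{d+1}+\eta}mn$. The triangle inequality finishes the proof.
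\end{proof}

It remains to prove sharpness. The lower bound on $\gamma_2$ is due to Chazelle and Lvov \cite{CL} in the plane and to Adibelli and Tomon \cite{AT} in general. For completeness we give a short argument, using a grid of the kind considered in \cite{AS}. Write $[H]=\{1,\dots,H\}$.

\begin{lemma}\label{lem:grid}
Let $P=[H]^{d-1}\times[dH^2]$, with points written as $(x,z)$. Let $Q$ consist of the hyperplanes $z=\langle a,x\rangle+b$ with $a\in[H]^{d-1}$ and $b\in[H^2]$. Then $m=dH^{d+1}$, $n=H^{d+1}$, $I=H^{2d}$, and
$$\|M\|_\tr\ge c\sqrt{nI},\qquad\text{where }c=\tfrac12\cdot 5^{-(d-1)/2}.$$
\end{lemma}

\begin{proof}
Each hyperplane contains exactly $H^{d-1}$ points, which gives the value of $I$. Let $\Xi$ be the set of $\xi\in[0,1)$ such that $\xi,2\xi,\dots,H\xi$ all have distance at least $1/(4H)$ from the integers. Its measure is at least $\frac12$.

The large sieve inequality \cite{MV} states that if real numbers $\theta_j$ are $\rho$-separated modulo $1$, then the matrix $(e^{2\pi i\theta_jx})_{j,\,x\in[H]}$ has operator norm at most $\sqrt{H+\rho^{-1}}$. For $\xi\in\Xi$ we apply it to $\theta_j=j\xi$, $j\in[H]$, and take a tensor power. Thus the matrix $(e^{2\pi i\xi\langle a,x\rangle})_{a,x\in[H]^{d-1}}$ has norm at most $(5H)^{(d-1)/2}$. By Parseval's identity in $z$ and $b$, the same bound holds for the matrix
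$$T\big((x,z),(a,b)\big)=\int_\Xi e^{2\pi i\xi(z-\langle a,x\rangle-b)}\,d\xi.$$
The entries of $T$ at incidences equal the measure of $\Xi$. Hence $I/2\le\langle M,T\rangle\le(5H)^{(d-1)/2}\|M\|_\tr$. Since $I/n=H^{d-1}$, this is the claimed bound.
\end{proof}

\begin{proof}[Proof of sharpness in Theorems \ref{thm:main}, \ref{thm:disc} and \ref{thm:rank}]
Take the configuration in Lemma \ref{lem:grid}. Uniform weights in \eqref{eq:gamma} give $\gamma_2(M)\gtrsim H^{(d-1)/2}\gtrsim m^{\frac12-\frac1{d+1}}$. By \eqref{eq:MNT}, some subset of $P$ has discrepancy $\gtrsim m^{\frac12-\frac1{d+1}}/\log m$. As $\disc_d$ is nondecreasing and at least $1$, the lower bound in Theorem \ref{thm:disc} follows for all $m\ge2$.

Let $s_1\ge\dots\ge s_n$ be the singular values of $M$, so that $\sum s_j^2=I$. If $k\le c^2n/4$, then $\sum_{j\le k}s_j\le\sqrt{kI}\le\frac c2\sqrt{nI}$, and so $\sum_{j>k}s_j\ge\frac c2\sqrt{nI}$. Hence every real matrix $L$ of rank at most $k$ satisfies
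\begin{equation}\label{eq:lower}
\|M-L\|_F^2\ge\sum_{j>k}s_j^2\ge\frac{c^2I}4\gtrsim\frac{mn}{H^2}.
\end{equation}
Given $k$, choosing the least $H$ with $k\le c^2H^{d+1}/4$ proves the lower bound in Theorem \ref{thm:rank}.

Finally, suppose Theorem \ref{thm:main} held with an exponent $\alpha<\frac{d+1}{d+3}$, which we may assume is at least $\frac12$. Take $k=\lfloor c^2n/4\rfloor$. Then \eqref{eq:tail} and \eqref{eq:lower} give $H^{-2}\lesssim(mn)^{3\eta}H^{-(d+1)(1-\alpha)/\alpha}$. Since $(d+1)(1-\alpha)/\alpha>2$, this fails for small $\eta$ and large $H$.
\end{proof}

\begin{remark}
Theorem \ref{thm:disc} also determines the exponent for $j$-flats in any ambient dimension greater than $j$. A generic projection to $\R^{j+1}$ preserves the incidences between a finite set and the flats of dimension at most $j$ that it spans, so the exponent is $\frac12-\frac1{j+2}$. The results do not extend to finite fields. For the $m$ points of a finite projective space of dimension $d$, all singular values of $M$ but one have order $m^{\frac12-\frac1{2d}}$.
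\end{remark}

\begin{remark}
The $\eta$ in our exponents comes from Lemma \ref{lem:partition}, and we do not know whether it can be replaced by logarithmic factors. Nor do we know whether the negative signs in Theorem \ref{thm:main} can be avoided. Since stars are allowed in the decomposition, our argument does not improve the known bounds on the number of incidences in $K_{s,s}$-free configurations.
\end{remark}

\end{document}
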